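\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Logarithmic Sobolev bounds for NLS]{Logarithmic bounds on higher Sobolev norms for NLS in three and more space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study polynomial nonlinear Schr\"odinger equations on $\R^d$, $d\geq 3$, whose solutions need not scatter. We show that if a solution stays bounded in $H^1$ and does not concentrate at small scales, then its $H^s$-norm grows at most like a power of $\log t$. For the cubic-quintic equation on $\R^3$, this holds for all data in $H^s$. The proof rests on a long-time, frequency-localized Strichartz estimate, which we derive from a superlinear recurrence in the frequency.
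\end{abstract}

\maketitle

\section{Introduction}

We study the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta)u=F(u),\\
u(0)=u_0\in H_x^s(\R^d),
\end{cases}
\end{equation}
where $d\geq3$ and $s\geq 1$. Here $F$ is a polynomial in $u$ and $\bar u$ whose monomials all have degree between $3$ and $n$. We impose no sign condition. The critical Sobolev and Lebesgue exponents for the terms of degree $n$ are
\[
s_c=\tfrac d2-\tfrac2{n-1}\quad\text{and}\quad q_c=\tfrac{d(n-1)}2.
\]
Our main example is the cubic-quintic equation
\begin{equation}\label{cq}
(i\partial_t+\Delta)u=-|u|^2u+|u|^4u,\qquad x\in\R^3.
\end{equation}
Its $H_x^1$ solutions are global and bounded in $H_x^1$ \cite{TVZ,Zhang}. Many of them do not scatter, as the equation has solitons \cite{KOPV}. We ask how quickly the higher Sobolev norms of such solutions can grow.

Let us fix some terminology. We write $P_{>K}$ for the Fourier projection onto the complement of the cube $[-K,K]^d$.

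\begin{definition}
A \emph{bounded solution} to \eqref{nls} is a function $u:[0,\infty)\times\R^d\to\C$ in $C_tL_x^2\cap L_t^\infty(H_x^1\cap L_x^{q_c})$ such that
\[
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt'
\]
in $H_x^{-1}$ for all $t\geq0$. We call it \emph{non-concentrating} if
\begin{equation}\label{NC}
\omega(K):=\sup_{t\geq0}\|P_{>K}u(t)\|_{L_x^{q_c}}\to0\quad\text{as}\quad K\to\infty.
\end{equation}
\end{definition}

Condition \eqref{NC} involves no spatial localization and no smallness at low frequencies. By Sobolev embedding, it holds whenever $u\in L_t^\infty H_x^\sigma$ for some $\sigma>s_c$. In particular, it is automatic for the focusing cubic equation on $\R^3$, where $s_c=\frac12$.

We prove the following two theorems.

\begin{theorem}\label{T}
Let $d\geq3$ and $s\geq1$. If $u$ is a bounded, non-concentrating solution to \eqref{nls} with $u_0\in H_x^s$, then
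\begin{equation}\label{main}
\|u(t)\|_{H_x^s}\leq C\|u_0\|_{H_x^s}+C\,[\log(e+t)]^{36n(s-1)}\quad\text{for all}\quad t\geq0.
\end{equation}
The constant $C$ depends only on $d$, $F$, $s$, the norm of $u$ in $L_t^\infty(H_x^1\cap L_x^{q_c})$, and the rate of convergence in \eqref{NC}.
\end{theorem}

\begin{theorem}\label{T:cq}
Every solution to \eqref{cq} with data in $H_x^1(\R^3)$ is non-concentrating. Consequently, for every $s>1$ and every $u_0\in H_x^s(\R^3)$,
\[
\|u(t)\|_{H_x^s}\leq C(s,\|u_0\|_{H_x^s})\,[\log(e+|t|)]^{180(s-1)}\quad\text{for all}\quad t\in\R.
\]
\end{theorem}

The growth of higher Sobolev norms measures the transfer of energy to high frequencies; see Bourgain's problem list \cite{Bo00}. When a solution obeys global Strichartz bounds, these norms stay bounded. Without such bounds, iteration of the local theory gives only an exponential estimate. Bourgain \cite{Bo96} and Staffilani \cite{St} improved this to a polynomial estimate for a range of energy-subcritical models. The exponents have since been lowered, and the class of equations enlarged, by means of bilinear estimates, almost conservation laws, normal forms, and modified energies \cite{CDKS,CKO,KRS,PTV,So}. These arguments control the increment of the norm on short time intervals and then sum the increments, which produces a power of $t$.

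Much slower growth is known for \emph{linear} equations on the torus with time-dependent potentials. Bourgain \cite{Bo99} proved an $O(t^\eps)$ bound for smooth potentials, and Wang \cite{Wang} proved a logarithmic bound for analytic potentials on the circle. Theorems~\ref{T} and~\ref{T:cq} give a bound of the latter type for nonlinear equations and large data. We are not aware of an earlier logarithmic bound that covers all solutions to a non-integrable NLS with solitons.

The work closest in spirit to ours is that of Tao \cite{Tao04,Tao07} on $H_x^1$-bounded solutions. For radial solutions to the cubic equation on $\R^3$, he showed that the non-radiative part is asymptotically smooth in the energy topology. In dimensions $d\geq5$, he constructed a compact attractor. These results do not bound the $H_x^s$-norm of the solution itself, since the emitted radiation is only controlled in $H_x^1$.

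We have not tried to optimize the power of the logarithm, and we do not know whether the logarithm can be removed. Our argument uses the integrability of the dispersive decay, so it does not cover $d\in\{1,2\}$.

\subsection{Outline of the proof of Theorem~\ref{T}}
A solution that does not scatter may emit radiation for all time. If it emits at frequency $M$ with amplitude $y(M)$ on each unit time interval, then by time $t$ this radiation may have $L_x^2$-norm of size $t^{1/2}y(M)$. To prove \eqref{main}, we will show that $y(M)$ decays like $\exp(-cM^\beta)$, where from now on
\[
\beta:=\tfrac1{36n}.
\]
Only the frequencies $M\lesssim(\log t)^{1/\beta}$ can then be affected, and at these frequencies we use the $H_x^1$-bound. The argument also yields the following description of the solution.

\begin{theorem}[Decomposition]\label{T:dec}
Under the hypotheses of Theorem~\ref{T}, we may write $u=v+w$, where
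\[
\|w\|_{L_t^\infty H_x^s}\leq C\|u_0\|_{H_x^s}\quad\text{and}\quad\|\partial_x^\alpha v\|_{L_{t,x}^\infty}\leq C^{|\alpha|+1}(|\alpha|!)^{1/\beta}
\]
for all multi-indices $\alpha$. In particular, the $H_x^s$-norm of $u(t)$ on a unit ball is bounded uniformly in $t$ and in the center of the ball.
\end{theorem}

To measure the rate of emission, we need a norm in which old radiation is small. We let $x_M(j)$ be the norm of $P_{>M}u$ on the time interval $[j,j+1]$ in the sum of the endpoint Strichartz space and a space with larger spatial exponent. Strichartz estimates control the recent part of the Duhamel integral, while the dispersive estimate controls the remote part. Similar splittings appear in the long-time Strichartz estimates of \cite{DMMZ,KV3D}; the idea of proving such estimates by a recurrence in the frequency is due to Dodson \cite{Do}.

We establish two recurrences (Proposition~\ref{P:rec}). The first is linear: it bounds $x_M$ by a small multiple of $x_{M/n}$. The smallness comes from \eqref{NC} and local smoothing. On its own, this recurrence gives decay faster than any power of $M$, which leads only to an $O(t^\eps)$ bound.

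The second recurrence is superlinear. To raise the frequency of a wave by $K$, the nonlinearity must contain a second factor of frequency $\gtrsim K$. We bound this factor by a positive power of $x_K$. Roughly speaking, we obtain
\[
x_M\lesssim \sum_K x_{M-2nK}\,x_K^{1/9},
\]
which is compatible with the decay $\exp(-cM^\beta)$. In this respect the argument resembles the use of exponential Fourier weights for parabolic equations \cite{FT}.

Of course, $x_M(j)$ cannot decay this quickly for every $j$. The data lie only in $H_x^s$, and their high frequencies may focus at arbitrarily late times. What we prove in Proposition~\ref{P:decay} is that the \emph{excess} of $x_M(j)$ over $y(M)$ is square-summable in $j$ and is controlled by the data. For this we choose between the two recurrences separately on each unit interval.

Section~\ref{S:notation} contains notation and linear estimates. We derive the recurrences in Section~\ref{S:rec} and solve them in Section~\ref{S:decay}, where we also prove Theorems~\ref{T} and~\ref{T:dec}. In Section~\ref{S:cq}, we rule out concentration for the energy-critical equation \eqref{cq}, which gives Theorem~\ref{T:cq}.

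\section{Notation and useful lemmas}\label{S:notation}

The notation $A\lesssim B$ means $A\leq CB$. In Sections~\ref{S:rec} and~\ref{S:decay}, the constant may depend on the quantities listed in Theorem~\ref{T}, and on nothing else unless indicated by a subscript. We write $r'$ for the exponent dual to $r$, and $a_+=\max\{a,0\}$.

\subsection{Basic harmonic analysis}
For real $K>0$, let $P_{\leq K}$ be the sharp Fourier projection onto $[-K,K]^d$, so that $P_{>K}=1-P_{\leq K}$. We set $P_{\leq0}=0$, $P_{\leq\infty}=1$, and
\[
P_{K<\cdot\leq K'}=P_{\leq K'}-P_{\leq K},\qquad Q_M=P_{M<\cdot\leq 2M}.
\]
We abbreviate $u_{\leq K}=P_{\leq K}u$, and similarly for the other projections. These operators commute with one another, with $e^{it\Delta}$, and with complex conjugation. By the boundedness of the Hilbert transform, they are bounded on $L_x^q$ for each $1<q<\infty$, uniformly in $K$ and $K'$. We never apply them on $L_x^1$ or $L_x^\infty$.

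If $\widehat f$ is supported in $[-K,K]^d$, Bernstein's inequality states that
\[
\|f\|_{L_x^q}\lesssim K^{\frac dr-\frac dq}\|f\|_{L_x^r}\quad\text{for}\quad1\leq r\leq q\leq\infty.
\]
We also use the refined Sobolev inequality of \cite{GMO} on $\R^3$:
\begin{equation}\label{GMO}
\|f\|_{L_x^6}\lesssim\|\nabla f\|_{L_x^2}^{\frac13}\Bigl(\sup_{N\in2^{\mathbb Z}}N^{-\frac12}\|Q_Nf\|_{L_x^\infty}\Bigr)^{\frac23}.
\end{equation}
This is usually stated with smooth Littlewood--Paley projections. That version implies \eqref{GMO}, because a smooth projection is bounded on $L_x^\infty$ and annihilates all but a bounded number of the $Q_Nf$.

\subsection{Strichartz estimates}
We fix the exponents
\[
r_0=\tfrac{2d}{d-2}\quad\text{and}\quad r_1=\tfrac{4d}{2d-5}>r_0.
\]
The endpoint Strichartz estimate of Keel and Tao \cite{KT} states that if $(i\partial_t+\Delta)f=G$, then
\begin{equation}\label{Str}
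\|f\|_{L_t^\infty L_x^2}+\|f\|_{L_t^2L_x^{r_0}}\lesssim\|f(0)\|_{L_x^2}+\|G\|_{L_t^2L_x^{r_0'}+L_t^1L_x^2}.
\end{equation}
We chose $r_1$ so that the dispersive estimate reads
\begin{equation}\label{disp}
\|e^{it\Delta}\phi\|_{L_x^{r_1}}\lesssim|t|^{-\frac54}\|\phi\|_{L_x^{r_1'}}.
\end{equation}

For integers $j\geq0$, let $I_j=[j,j+1]$. On $I_j\times\R^d$ we define
\[
X_j=L_t^2L_x^{r_0}+L_t^2L_x^{r_1}\quad\text{and}\quad Y_j=L_t^2L_x^{r_0'}\cap L_t^2L_x^{r_1'}.
\]
We also set
\[
Z=L_x^{\frac{2d}5}\cap L_x^{\frac d2}\quad\text{and}\quad E=L_x^{\frac{4d}5}\cap L_x^{q_c}.
\]
Note that $2<\frac{4d}5<d\leq q_c$. If $r,\tilde r\in\{r_0,r_1\}$, then $1-\frac1r-\frac1{\tilde r}\in[\frac2d,\frac5{2d}]$. Thus H\"older's inequality gives
\begin{equation}\label{Holder}
\|Vf\|_{Y_j}\lesssim\|V\|_{L_t^\infty(I_j;Z)}\|f\|_{X_j}.
\end{equation}

We denote the contribution of $I_l$ to the Duhamel integral by
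\[
\K_lG(t)=\int_{I_l\cap[0,t]}e^{i(t-t')\Delta}G(t')\,dt'.
\]

\begin{lemma}\label{L:block}
For $j\geq l\geq0$, we have
\[
\|\K_lG\|_{X_j}\lesssim(1+j-l)^{-\frac54}\|G\|_{Y_l}.
\]
If the spatial Fourier transform of $G$ is supported in $[-M,M]^d$ with $M\geq1$, then also
\[
\|\K_lG\|_{L_{t,x}^\infty(I_j\times\R^d)}\lesssim M^{\frac d2}(1+j-l)^{-\frac54}\|G\|_{Y_l}.
\]
\end{lemma}

\begin{proof}
If $j\leq l+1$, then \eqref{Str} bounds $\K_lG$ in $L_t^2L_x^{r_0}\cap L_t^\infty L_x^2$. If $j\geq l+2$, then \eqref{disp} bounds it in $L_t^\infty(I_j;L_x^{r_1})$ by $C(j-l)^{-5/4}\|G\|_{Y_l}$. This gives the first claim, and the second follows from Bernstein.
\end{proof}

The next lemma is a weighted form of the local smoothing estimate of \cite{KPV}.

\begin{lemma}[Local smoothing]\label{L:smooth}
Suppose that $W\in L_x^1$ and that $\widehat W$ is supported in $[-K,K]^d$. Then
\[
\bigl\||W|^{\frac12}e^{it\Delta}P_{>M}\psi\bigr\|_{L_{t,x}^2}\lesssim K^{\frac{d-1}2}M^{-\frac12}\|W\|_{L_x^1}^{\frac12}\|\psi\|_{L_x^2}.
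\]
\end{lemma}

\begin{proof}
After splitting $P_{>M}\psi$ into $2d$ pieces and permuting the coordinates, we may assume that $\widehat\psi$ is supported in $\{\xi_1>M\}$ or in $\{\xi_1<-M\}$. Write $x=(x_1,x')$. We change variables from $\xi_1$ to $|\xi|^2$, with Jacobian $2|\xi_1|$, and apply Plancherel in $(t,x')$. This gives
\[
\sup_{x_1}\|e^{it\Delta}\psi\|_{L_{t,x'}^2}\lesssim M^{-\frac12}\|\psi\|_{L_x^2}.
\]
Bernstein in $x'$ gives $\int\sup_{x'}|W|\,dx_1\lesssim K^{d-1}\|W\|_{L_x^1}$, and the lemma follows.
\end{proof}

\section{Two recurrences}\label{S:rec}

In this section and the next, $u$ is a bounded, non-concentrating solution to \eqref{nls}. For $M>0$ and $j\geq0$, we define
\[
x_M(j)=\|u_{>M}\|_{X_j}.
\]
As $H_x^1\subset L_x^{r_0}$, we have
\begin{equation}\label{xbdd}
x_M(j)\lesssim1\quad\text{uniformly in $M$ and $j$}.
\end{equation}

By a \emph{factor} we mean a function $u_{K<\cdot\leq K'}$ with $0\leq K<K'\leq\infty$, or its complex conjugate. A \emph{potential} is a product $V=g_1\cdots g_m$ of $m$ factors, where $2\leq m\leq n-1$. For such $m$, the exponents $\frac{2dm}5$ and $\frac{dm}2$ lie in $[\frac{4d}5,q_c]$. Hence
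\begin{equation}\label{pot}
\|V(t)\|_Z\lesssim\prod_{i=1}^m\|g_i(t)\|_E\lesssim\min_i\|g_i(t)\|_E\lesssim1.
\end{equation}
In particular, $F(u)\in L_t^\infty L_x^{r_0'}$, and so
\begin{equation}\label{ut}
\|\partial_tu\|_{L_t^\infty H_x^{-1}}\lesssim1.
\end{equation}
Interpolating \eqref{NC} with the $L_x^2$-bound, we also find that
\begin{equation}\label{NC2}
\tilde\omega(K):=\|u_{>K}\|_{L_t^\infty E}\to0\quad\text{as}\quad K\to\infty.
\end{equation}

Potentials need not be small. However, their effect on high frequencies is small, as we now show. We let
\[
\kappa(j)=c\,(1+j)^{-\frac98},\quad\text{with $c$ chosen so that}\quad\sum_{j\geq0}\kappa(j)=1.
\]

\begin{lemma}[Smallness at high frequency]\label{L:small}
There is a nonincreasing function $\eps(M)$, tending to zero as $M\to\infty$, such that
\[
\|\K_lP_{>M}(Vf)\|_{X_j}\leq\eps(M)\kappa(j-l)\|f\|_{X_l}
\]
for every potential $V$, every $f\in X_l$, and all $j\geq l\geq0$.
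\end{lemma}

\begin{proof}
By Lemma~\ref{L:block}, \eqref{Holder}, and \eqref{pot}, the operator $f\mapsto\K_lP_{>M}(Vf)$ from $X_l$ to $X_j$ has norm $\lesssim(1+j-l)^{-5/4}$. Let $\theta(M)$ be the supremum of these norms over $V$, $j$, and $l$. A geometric mean of the two bounds gives $C\theta(M)^{1/10}(1+j-l)^{-9/8}$. It therefore suffices to prove that $\theta(M)\to0$. We may assume that $\|f\|_{L_t^2L_x^r(I_l\times\R^d)}=1$ for some $r\in\{r_0,r_1\}$.

Fix $K\geq1$ and a positive integer $L$. Let $V_K$ be obtained from $V$ by applying $P_{\leq K}$ to each factor. By \eqref{pot},
\[
\|V-V_K\|_{L_t^\infty Z}\lesssim\tilde\omega(K).
\]
By \eqref{ut} and Bernstein, each factor of $V_K$ is bounded and Lipschitz in time with values in $L_x^2\cap L_x^\infty$. There are at least two factors, so $V_K$ is bounded and Lipschitz with values in $L_x^1\cap L_x^\infty$. We write $C_K$ for the resulting constants, which do not depend on $V$ or $l$.

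Divide $I_l$ into $L$ intervals $J_m=[t_m,t_{m+1})$ of equal length, and set $W(t)=W_m:=V_K(t_m)$ for $t\in J_m$. Then
\begin{equation}\label{freeze}
\|\K_lP_{>M}((V-W)f)\|_{X_j}\lesssim\tilde\omega(K)+C_KL^{-1}.
\end{equation}
For the remaining term, we write
\begin{equation}\label{split}
\begin{aligned}
\K_lP_{>M}(Wf)(t)&=\sum_m\mathbf 1_{t\geq t_{m+1}}\,e^{it\Delta}\phi_m\\
&\quad+\sum_m\mathbf 1_{J_m}(t)\int_{t_m}^te^{i(t-t')\Delta}P_{>M}(W_mf)\,dt',
\end{aligned}
\end{equation}
where $\phi_m=\int_{J_m}e^{-it'\Delta}P_{>M}(W_mf)\,dt'$.

By H\"older, $\||W_m|^{1/2}f\|_{L_{t,x}^2}\leq C_K$. Duality and Lemma~\ref{L:smooth} then give $\|\phi_m\|_{L_x^2}\leq C_KM^{-1/2}$. By \eqref{Str}, the first sum in \eqref{split} has $L_t^2L_x^{r_0}$-norm at most $C_KLM^{-1/2}$.

The terms of the second sum have disjoint supports in time. By \eqref{Str} and H\"older, the $m$th term has $L_t^2L_x^{r_0}$-norm
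\[
\lesssim\|W_mf\|_{L_t^1L_x^2(J_m\times\R^d)}\leq C_KL^{-\frac12}\|f\|_{L_t^2L_x^r(J_m\times\R^d)}.
\]
Summing the squares in $m$ and recalling \eqref{freeze}, we obtain
\[
\theta(M)\lesssim\tilde\omega(K)+C_KL^{-\frac12}+C_KLM^{-\frac12}.
\]
By \eqref{NC2}, this is as small as we wish if we choose $K$, then $L$, and then $M$ sufficiently large.
\end{proof}

The following lemma supplies the superlinear gain.

\begin{lemma}\label{L:point}
For $1\leq K<K'<\infty$ and $j\geq0$,
\[
\|u_{K<\cdot\leq K'}\|_{L_t^\infty(I_j;E)}\lesssim(K')^{\frac d2}x_K(j)^{\frac19}.
\]
\end{lemma}

\begin{proof}
Let $g=u_{K<\cdot\leq K'}$ and $x=x_K(j)$. Bernstein and \eqref{ut} give
\[
\|g\|_{L_t^2L_x^\infty(I_j\times\R^d)}\lesssim(K')^{\frac d2-1}x\quad\text{and}\quad\|\partial_tg\|_{L_{t,x}^\infty}\lesssim(K')^{\frac d2+1}.
\]
For $t\in I_j$, we average over a subinterval of $I_j$ of length $\delta$ that contains $t$. We find
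\[
\|g(t)\|_{L_x^\infty}\lesssim\delta^{-\frac12}(K')^{\frac d2-1}x+\delta(K')^{\frac d2+1}.
\]
In view of \eqref{xbdd}, we may take $\delta\sim x^{2/3}/K'$, which gives $\|g(t)\|_{L_x^\infty}\lesssim(K')^{d/2}x^{2/3}$. Now $\|g(t)\|_{L_x^2}\lesssim1$, and $1-\frac2q\geq\frac16$ for $q\geq\frac{4d}5$. Interpolation and \eqref{xbdd} complete the proof.
\end{proof}

We now define
\[
\lambda_M(j)=\|e^{it\Delta}P_{>M}u_0\|_{X_j},\qquad\Nl_M(l)=\sup_{j\geq l}\frac{\|\K_lP_{>M}F(u)\|_{X_j}}{\kappa(j-l)}.
\]
The Duhamel formula then implies
\begin{equation}\label{conv}
x_M(j)\leq\lambda_M(j)+\sum_{l=0}^j\kappa(j-l)\,\Nl_M(l).
\end{equation}

\begin{proposition}[Recurrences]\label{P:rec}
After multiplying $\eps(M)$ by a constant, we have the following for every $l\geq0$.
\begin{itemize}
\item[(i)] For all $M>0$,
\begin{equation}\label{rec1}
\Nl_M(l)\leq\eps(M)\,x_{M/n}(l)\quad\text{and}\quad\|P_{>M}F(u)\|_{Y_l}\lesssim x_{M/n}(l).
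\end{equation}
\item[(ii)] Given $M>0$ and an integer $J\geq0$, set
\[
K_i=2^{i-J}\tfrac M{2n},\quad L_i=M-nK_i\quad(0\leq i\leq J),\qquad L_{J+1}=K_J.
\]
If $K_0\geq1$, then
\begin{equation}\label{rec2}
\Nl_M(l)\leq\eps(M)\,x_{L_0}(l)+C\sum_{i=0}^JK_i^{\frac d2}\,x_{K_i}(l)^{\frac19}\,x_{L_{i+1}}(l),
\end{equation}
where $C$ is independent of $M$, $J$, and $l$.
\end{itemize}
\end{proposition}

\begin{proof}
As $P_{>M}F(u_{\leq M/n})=0$, we have $P_{>M}F(u)=P_{>M}[F(u)-F(u_{\leq M/n})]$. The difference in brackets is a finite linear combination of terms $Vf$, where $V$ is a potential and $f$ is $u_{>M/n}$ or its conjugate. Thus (i) follows from Lemma~\ref{L:small}, \eqref{Holder}, and \eqref{pot}.

For (ii), write $F'(z)\zeta=F_z(z)\zeta+F_{\bar z}(z)\bar\zeta$, and let
\[
G_K=F(u_{\leq K})+F'(u_{\leq K})u_{>K}.
\]
This is the part of $F(u)$ with at most one factor of frequency greater than $K$. By considering Fourier supports, we see that
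\[
P_{>M}G_K=P_{>M}[F'(u_{\leq K})u_{>L}]\quad\text{whenever}\quad K\leq L\leq M-nK.
\]
Since $K_i\leq\frac M{2n}$ and $L_i\geq\frac M2$ for $i\leq J$, we may use this identity with $(K,L)$ equal to $(K_0,L_0)$, and also to $(K_i,L_{i+1})$ or $(K_{i+1},L_{i+1})$ for $i<J$. Telescoping, we get
\begin{align}
P_{>M}F(u)&=P_{>M}[F'(u_{\leq K_0})u_{>L_0}]\label{t1}\\
&\quad+\sum_{i=0}^{J-1}P_{>M}\bigl[\bigl(F'(u_{\leq K_{i+1}})-F'(u_{\leq K_i})\bigr)u_{>L_{i+1}}\bigr]\label{t2}\\
&\quad+P_{>M}[F(u)-G_{K_J}].\label{t3}
\end{align}

By Lemma~\ref{L:small}, the contribution of \eqref{t1} to $\Nl_M(l)$ is $\lesssim\eps(M)x_{L_0}(l)$.

In the $i$th term of \eqref{t2}, the coefficient of $u_{>L_{i+1}}$ is a combination of potentials, each containing the factor $u_{K_i<\cdot\leq2K_i}$ or its conjugate. By Lemma~\ref{L:block}, \eqref{Holder}, \eqref{pot}, and Lemma~\ref{L:point}, this contributes the $i$th summand in \eqref{rec2}.

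Finally, each monomial in \eqref{t3} has at least two factors equal to $u_{>K_J}$, up to conjugation. We split one of them as $u_{>L_0}+u_{K_J<\cdot\leq L_0}$. The first piece gives a potential times $u_{>L_0}$, which we estimate like \eqref{t1}. The second piece gives $u_{>K_J}$ times a potential containing $u_{K_J<\cdot\leq L_0}$. As $L_0\leq2nK_J$, the argument used for \eqref{t2} bounds this by the summand $i=J$ in \eqref{rec2}.
\end{proof}

\section{Long-time frequency decay}\label{S:decay}

We now solve the recurrences. We describe the data by the frequency envelope
\[
c(M)=\sup_{1\leq N\leq M}\bigl(\tfrac NM\bigr)^{s+1}\|P_{>N}u_0\|_{L_x^2},\qquad M\geq1.
\]
From the definition,
\begin{equation}\label{slow}
c(N)\leq\bigl(\tfrac MN\bigr)^{s+1}c(M)\quad\text{for}\quad1\leq N\leq M.
\end{equation}
With $M$ and $N$ ranging over dyadic integers, we also have
\begin{equation}\label{env}
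\sum_MM^{2s}c(M)^2\lesssim\sum_{N\leq M}\bigl(\tfrac NM\bigr)^2N^{2s}\|P_{>N}u_0\|_{L_x^2}^2\lesssim\|u_0\|_{H_x^s}^2.
\end{equation}
By \eqref{Str}, there is a constant $C_0$ such that
\begin{equation}\label{lin}
\|\lambda_M\|_{\ell^2}\leq C_0\,c(M).
\end{equation}
Here and below, $\ell^2$-norms are taken in the time index. We fix
\[
B=9(\tfrac d2+1)+s+2.
\]

\begin{proposition}[Long-time frequency decay]\label{P:decay}
There are constants $C_1$ and $R$ with the following property. Let
\[
h(M)=\bigl(\tfrac MR\bigr)^\beta,\qquad y(M)=C_1M^{-B}e^{1-h(M)},\qquad z_M(j)=\bigl(x_M(j)-y(M)\bigr)_+.
\]
Then
\begin{equation}\label{goal}
\|z_M\|_{\ell^2}\leq2C_0\,c(M)\quad\text{for all}\quad M\geq1.
\end{equation}
\end{proposition}

\begin{proof}
We first prove polynomial decay and then upgrade it.

\textbf{Step 1.} We find $C_1$ such that $\tilde z_M:=(x_M-C_1M^{-B})_+$ obeys
\begin{equation}\label{step1}
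\|\tilde z_M\|_{\ell^2}\leq2C_0\,c(M)\quad\text{for all}\quad M\geq1.
\end{equation}
Choose $R_0\geq n$ with $\eps(R_0)n^B\leq\frac12$. By \eqref{xbdd}, we can choose $C_1$ so that $\tilde z_M=0$ for $1\leq M\leq R_0$. For $M>R_0$, \eqref{conv} and \eqref{rec1} give
\[
x_M\leq\lambda_M+\tfrac12C_1M^{-B}+\tfrac12n^{-B}\,\kappa*\tilde z_{M/n}.
\]
If \eqref{step1} holds at $M/n$, then Young's inequality, \eqref{lin}, and \eqref{slow} imply
\[
\|\tilde z_M\|_{\ell^2}\leq C_0c(M)+n^{s+1-B}C_0c(M)\leq2C_0c(M).
\]
Thus \eqref{step1} follows by induction.

\textbf{Step 2.} Let $R\geq4n$ be a large constant, to be chosen at the end. No implicit constant below depends on $R$. For $M\leq R$ we have $y(M)\geq C_1M^{-B}$, so \eqref{goal} follows from \eqref{step1}. We fix $M>R$ and assume that \eqref{goal} holds at all frequencies in $[1,M-1]$.

Let $J\geq0$ be the smallest integer with $2^J\geq h(M)$, and define $K_i$ and $L_i$ as in Proposition~\ref{P:rec}. Then
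\begin{equation}\label{K0}
\frac R{4n}\leq\frac M{4n\,h(M)}\leq K_0\leq\frac M{2n\,h(M)}.
\end{equation}
In particular, $K_i$, $L_i$, and $M/n$ all lie in $[1,M-1]$.

We need to compare the values of $y$ at these frequencies. As $h'(L)\leq2\beta h(M)/M$ for $L\in[\frac M2,M]$, the last inequality in \eqref{K0} gives $h(M)-h(L_0)\leq1$. For $i<J$, we have $L_{i+1}=M-2nK_i$, and so
\[
h(M)-h(L_{i+1})\leq4n\beta\,\tfrac{K_i}M\,h(M)\leq4n\beta\,h(K_i)=\tfrac19h(K_i).
\]
For $i=J$, we have
\[
h(M)-h(L_{J+1})=\bigl((2n)^\beta-1\bigr)h(K_J)\leq2n\beta\,h(K_J)\leq\tfrac19h(K_J).
\]
Every $L_i$ is at least $\frac M{2n}$, so we conclude that
\begin{equation}\label{compare}
y(L_0)\lesssim y(M)\quad\text{and}\quad e^{-\frac19h(K_i)}\,y(L_{i+1})\lesssim y(M)\quad\text{for}\quad0\leq i\leq J.
\end{equation}

We now estimate $\Nl_M(l)$, distinguishing two kinds of intervals $I_l$.

Suppose first that $x_{K_i}(l)\leq2y(K_i)$ for all $0\leq i\leq J$. By the choice of $B$,
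\[
K_i^{\frac d2}x_{K_i}(l)^{\frac19}\lesssim K_i^{-1}e^{-\frac19h(K_i)}.
\]
We insert this and the bound $x_L\leq y(L)+z_L$ into \eqref{rec2}. Using \eqref{compare} and $\sum_iK_i^{-1}\lesssim R^{-1}$, we find
\begin{equation}\label{good}
\Nl_M(l)\lesssim\bigl(\eps(R)+R^{-1}\bigr)y(M)+\eps(R)z_{L_0}(l)+\sum_{i=0}^JK_i^{-1}z_{L_{i+1}}(l).
\end{equation}

Suppose instead that $x_{K_i}(l)>2y(K_i)$ for some $i$. Then $y(K_i)<z_{K_i}(l)$. As $K_i\leq M/n$ and $h$ is increasing,
\[
y(M/n)\leq\bigl(\tfrac{nK_i}M\bigr)^By(K_i)\leq\bigl(\tfrac{nK_i}M\bigr)^Bz_{K_i}(l).
\]
In this case we use \eqref{rec1}, which gives
\begin{equation}\label{bad}
\Nl_M(l)\leq\eps(R)\Bigl[z_{M/n}(l)+\sum_{i=0}^J\bigl(\tfrac{nK_i}M\bigr)^Bz_{K_i}(l)\Bigr].
\end{equation}

Let $\zeta(l)$ be the sum of all the terms involving $z$ on the right-hand sides of \eqref{good} and \eqref{bad}. The inductive hypothesis and \eqref{slow} yield
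\begin{align*}
\|\zeta\|_{\ell^2}&\lesssim\Bigl[\eps(R)+R^{-1}+\eps(R)\sum_{i=0}^J\bigl(\tfrac{nK_i}M\bigr)^B\bigl(\tfrac M{K_i}\bigr)^{s+1}\Bigr]c(M)\\
&\lesssim\bigl(\eps(R)+R^{-1}\bigr)c(M),
\end{align*}
where we used $B\geq s+2$ to sum the geometric series. Hence, if $R$ is sufficiently large, we have
\[
\Nl_M(l)\leq y(M)+\zeta'(l)\quad\text{for all $l$},\quad\text{with}\quad\zeta'\geq0\quad\text{and}\quad\|\zeta'\|_{\ell^2}\leq C_0c(M).
\]
As $\sum\kappa=1$, \eqref{conv} now gives $z_M\leq\lambda_M+\kappa*\zeta'$. Together with \eqref{lin} and Young's inequality, this proves \eqref{goal} at frequency $M$ and closes the induction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T} and~\ref{T:dec}]
From here on, implicit constants may depend on $R$. Let $M_0$ be the smallest dyadic integer with $M_0\geq n$. For dyadic $M\geq M_0$, let $\mathcal G_M$ be the set of $l$ for which $x_{M/n}(l)\leq2y(M/n)$. By \eqref{rec1},
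\[
\|Q_MF(u)\|_{Y_l}\lesssim\begin{cases}y(M/n)&\text{if }l\in\mathcal G_M,\\ z_{M/n}(l)&\text{if }l\notin\mathcal G_M.\end{cases}
\]
We write $Q_Mu=v_M+w_M$, where
\[
v_M=-i\sum_{l\in\mathcal G_M}\K_lQ_MF(u),\qquad w_M=e^{it\Delta}Q_Mu_0-i\sum_{l\notin\mathcal G_M}\K_lQ_MF(u).
\]
By \eqref{Str}, Proposition~\ref{P:decay}, and \eqref{slow},
\begin{equation}\label{wM}
\|w_M\|_{L_t^\infty L_x^2}\lesssim c(M)+\|z_{M/n}\|_{\ell^2}\lesssim c(M).
\end{equation}
By \eqref{Str} and Lemma~\ref{L:block}, respectively,
\begin{align}
\|v_M(t)\|_{L_x^2}&\lesssim(1+t)^{\frac12}M^{-B}e^{-h(M/n)},\label{vM2}\\
\|v_M\|_{L_{t,x}^\infty}&\lesssim M^{\frac d2-B}e^{-h(M/n)}.\label{vMi}
\end{align}

Set $w=\sum_Mw_M$ and $v=u_{\leq M_0}+\sum_Mv_M$. The bound on $w$ in Theorem~\ref{T:dec} follows from \eqref{wM} and \eqref{env}. The bound on $v$ follows from \eqref{vMi}, Bernstein's inequality for derivatives, and the elementary estimate
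\[
\sup_{M>0}M^ke^{-h(M/n)}\leq C^k(k!)^{1/\beta}.
\]

To prove \eqref{main}, fix $t\geq0$. Let $N\geq M_0$ be the smallest dyadic integer with $h(N/n)\geq\log(e+t)$, so that $N\lesssim[\log(e+t)]^{1/\beta}$. For $M\geq N$, \eqref{wM} and \eqref{vM2} give
\[
\|Q_Mu(t)\|_{L_x^2}\lesssim c(M)+M^{-B}.
\]
For the remaining frequencies we use the $H_x^1$-bound. By \eqref{env}, we obtain
\[
\|u(t)\|_{H_x^s}^2\lesssim N^{2(s-1)}\|u(t)\|_{H_x^1}^2+\sum_{M\geq N}M^{2s}\bigl(c(M)^2+M^{-2B}\bigr)\lesssim N^{2(s-1)}+\|u_0\|_{H_x^s}^2.
\]
This is \eqref{main}.
\end{proof}

\section{Preclusion of concentration}\label{S:cq}

In this section $d=3$ and $F(u)=-|u|^2u+|u|^4u$, so that $n=5$ and $q_c=6$. The quintic term is energy-critical, and so \eqref{NC} does not follow from the conservation laws. We will use the following known results.

\begin{proposition}[\cite{TVZ,Zhang}]\label{P:global}
For $u_0\in H_x^1(\R^3)$, equation \eqref{cq} has a unique global strong solution $u\in C_tH_x^1$. For every interval $I$ of length at most one,
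\[
\|u\|_{L_t^\infty H_x^1(\R\times\R^3)}+\|u\|_{L_{t,x}^{10}(I\times\R^3)}+\|\nabla u\|_{L_{t,x}^{10/3}(I\times\R^3)}\leq C(\|u_0\|_{H_x^1}).
\]
\end{proposition}

\begin{proposition}[Stability, {\cite[Theorem~3.8]{KVnote}}]\label{P:stab}
Let $I$ be a compact interval with $t_0\in I$, and suppose that $(i\partial_t+\Delta)u=|u|^4u+G$ on $I\times\R^3$. Assume that
\[
\|u\|_{L_t^\infty\dot H_x^1}+\|u\|_{L_{t,x}^{10}}+\|\phi\|_{\dot H_x^1}\leq A
\]
and
\[
\|e^{i(t-t_0)\Delta}(u(t_0)-\phi)\|_{L_{t,x}^{10}}+\|\nabla G\|_{L_{t,x}^{10/7}}\leq\delta,
\]
with $\delta$ sufficiently small depending on $A$. Then the solution to $(i\partial_t+\Delta)\tilde u=|\tilde u|^4\tilde u$ with $\tilde u(t_0)=\phi$ exists on $I$ and obeys $\|u-\tilde u\|_{L_{t,x}^{10}}\leq C(A)\delta^{c}$, where $c>0$ is an absolute constant.
\end{proposition}

If in addition $\phi\in H_x^2$, then persistence of regularity \cite[Lemma~3.12]{CKSTT} gives
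\begin{equation}\label{persist}
\|\nabla^2\tilde u\|_{L_t^{10}L_x^{30/13}(I\times\R^3)}\leq C(A)\|\phi\|_{\dot H_x^2}.
\end{equation}

Following Bourgain \cite{BoJAMS} and Tao \cite{Tao05}, we restart the solution just after a short interval on which it is small. The high frequencies present at that moment can no longer concentrate. As in \cite{TVZ,Zhang}, we treat the cubic term as an error on short intervals.

\begin{proof}[Proof of Theorem~\ref{T:cq}]
Implicit constants now depend only on $\|u_0\|_{H_x^1}$. Let $\eta>0$ be small, and fix $T\geq0$. We will bound $\|P_{>K}u(T)\|_{L_x^6}$ by a power of $\eta$, for all $K$ above a threshold that does not depend on $T$.

On any interval $J$ of length at most one, H\"older and Proposition~\ref{P:global} give
\begin{equation}\label{nl}
\|\nabla(|u|^4u)\|_{L_{t,x}^{10/7}}\lesssim\|u\|_{L_{t,x}^{10}}^4,\qquad\|\nabla(|u|^2u)\|_{L_{t,x}^{10/7}}\lesssim\|u\|_{L_{t,x}^5}^2\lesssim|J|^{\frac25}.
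\end{equation}

\textbf{Step 1.} We find $t_0\geq0$ in $[T-\eta,T]$, and $K_1\geq1$ independent of $T$, such that
\begin{equation}\label{incoming}
\|e^{i(t-t_0)\Delta}P_{>K_1}u(t_0)\|_{L_{t,x}^{10}([t_0,\infty)\times\R^3)}\lesssim\eta^{\frac25}.
\end{equation}
We first require that $\|P_{>K_1}u_0\|_{\dot H_x^1}\leq\eta$. If $T<\eta$, we take $t_0=0$, and \eqref{incoming} follows from Strichartz and Sobolev embedding.

If $T\geq\eta$, we divide $[T-\eta,T]$ into $\lceil\eta^{-10}\rceil$ intervals of equal length $\tau=\tau(\eta)$. On one of them, say $J=[t_0-\tau,t_0]$, we have $\|u\|_{L_{t,x}^{10}}\lesssim\eta$. For $t\geq t_0$, write
\[
e^{i(t-t_0)\Delta}u(t_0)=e^{it\Delta}u_0-i\int_Je^{i(t-t')\Delta}F(u)\,dt'+\psi(t),
\]
where
\[
\psi(t)=-i\int_0^{t_0-\tau}e^{i(t-t')\Delta}F(u)\,dt'.
\]
By Strichartz and \eqref{nl}, the first two terms contribute $O(\eta^{2/5})$ to \eqref{incoming}.

The function $\psi$ is the difference of the free evolutions of $u(t_0-\tau)$ and $u_0$. Strichartz therefore gives
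\[
\|\psi\|_{L_{t,x}^{10/3}}\lesssim1\quad\text{and}\quad\|P_{>K_1}\psi\|_{L_{t,x}^{10/3}}\lesssim K_1^{-1}.
\]
Since $F(u)\in L_t^\infty L_x^1$, the dispersive estimate gives $\|\psi(t)\|_{L_x^\infty}\lesssim\tau^{-1/2}$ for $t\geq t_0$. Hence $\|\psi\|_{L_{t,x}^{20}}\lesssim\tau^{-1/2}$ on $[t_0,\infty)\times\R^3$, and interpolation yields
\[
\|P_{>K_1}\psi\|_{L_{t,x}^{10}}\lesssim\|P_{>K_1}\psi\|_{L_{t,x}^{10/3}}^{\frac15}\|\psi\|_{L_{t,x}^{20}}^{\frac45}\lesssim K_1^{-\frac15}\tau^{-\frac25}.
\]
Increasing $K_1$ depending on $\eta$, we obtain \eqref{incoming}.

\textbf{Step 2.} We apply Proposition~\ref{P:stab} on $I=[t_0,T+\eta]$, with $G=-|u|^2u$ and $\phi=P_{\leq K_1}u(t_0)$. By \eqref{nl} and \eqref{incoming}, we may take $\delta\sim\eta^{2/5}$. Thus $\|u-\tilde u\|_{L_{t,x}^{10}}\lesssim\eta^a$ for some absolute constant $a>0$. On the other hand, Sobolev embedding and \eqref{persist} give
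\[
\|P_{>K}\tilde u\|_{L_{t,x}^{10}}\lesssim K^{-1}\|\nabla^2\tilde u\|_{L_t^{10}L_x^{30/13}}\lesssim K_1/K.
\]
We choose a dyadic $K_2\geq\max\{\eta^{-a}K_1,\eta^{-1/2}\}$ and conclude that
\begin{equation}\label{L10}
\|P_{>K_2}u\|_{L_{t,x}^{10}([T,T+\eta]\times\R^3)}\lesssim\eta^a.
\end{equation}

\textbf{Step 3.} Let $N\geq K_2$ be dyadic. By Bernstein, \eqref{L10}, and \eqref{ut},
\[
\|Q_Nu\|_{L_t^{10}L_x^\infty([T,T+\eta]\times\R^3)}\lesssim N^{\frac3{10}}\eta^a\quad\text{and}\quad\|\partial_tQ_Nu\|_{L_{t,x}^\infty}\lesssim N^{\frac52}.
\]
Averaging over $[T,T+\eta^aN^{-2}]\subset[T,T+\eta]$, we get
\[
\|Q_Nu(T)\|_{L_x^\infty}\lesssim N^{\frac12}\eta^{\frac{9a}{10}}.
\]
Now \eqref{GMO} gives $\|P_{>K_2}u(T)\|_{L_x^6}\lesssim\eta^{3a/5}$. The same bound then holds for $P_{>K}u(T)$ whenever $K\geq K_2$. Since $K_2$ is independent of $T$, this proves \eqref{NC}.

The threshold $K_2$ depends only on $\eta$, on $\|u_0\|_{H_x^1}$, and on the rate at which $P_{>K}u_0\to0$ in $\dot H_x^1$. For $s>1$, it is therefore controlled by $\eta$, $s$, and $\|u_0\|_{H_x^s}$. Theorem~\ref{T} with $n=5$ now gives the stated bound for $t\geq0$, and time reversal gives it for $t\leq0$.
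\end{proof}

\begin{thebibliography}{99}

\bibitem{Bo96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE.} Internat. Math. Res. Notices 1996, no. 6, 277--304.

\bibitem{BoJAMS} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case.} J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{Bo99} J. Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential.} J. Anal. Math. \textbf{77} (1999), 315--348.

\bibitem{Bo00} J. Bourgain, \emph{Problems in Hamiltonian PDE's.} Geom. Funct. Anal. 2000, Special Volume, Part I, 32--56.

\bibitem{CDKS} J. Colliander, J.-M. Delort, C. Kenig, and G. Staffilani, \emph{Bilinear estimates and applications to 2D NLS.} Trans. Amer. Math. Soc. \textbf{353} (2001), 3307--3325.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$.} Ann. of Math. (2) \textbf{167} (2008), 767--865.

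\bibitem{CKO} J. Colliander, S. Kwon, and T. Oh, \emph{A remark on normal forms and the ``upside-down'' I-method for periodic NLS: growth of higher Sobolev norms.} J. Anal. Math. \textbf{118} (2012), 55--82.

\bibitem{Do} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$.} J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{DMMZ} B. Dodson, C. Miao, J. Murphy, and J. Zheng, \emph{The defocusing quintic NLS in four space dimensions.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{34} (2017), 759--787.

\bibitem{FT} C. Foias and R. Temam, \emph{Gevrey class regularity for the solutions of the Navier--Stokes equations.} J. Funct. Anal. \textbf{87} (1989), 359--369.

\bibitem{GMO} P. G\'erard, Y. Meyer, and F. Oru, \emph{In\'egalit\'es de Sobolev pr\'ecis\'ees.} S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles, 1996--1997, Exp. No. IV, \'Ecole Polytechnique.

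\bibitem{KRS} A. Kapetanios, J. L. Rodrigo, and V. Sohinger, \emph{Bounds on the growth of high Sobolev norms of solutions to the fractional nonlinear Schr\"odinger equation on $\R^2$ and $\R^3$.} Preprint {\tt arXiv:2606.14384}.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates.} Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KPV} C. Kenig, G. Ponce, and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 255--288.

\bibitem{KOPV} R. Killip, T. Oh, O. Pocovnicu, and M. Visan, \emph{Solitons and scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\R^3$.} Arch. Ration. Mech. Anal. \textbf{225} (2017), 469--548.

\bibitem{KV3D} R. Killip and M. Visan, \emph{Global well-posedness and scattering for the defocusing quintic NLS in three dimensions.} Anal. PDE \textbf{5} (2012), 855--885.

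\bibitem{KVnote} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity.} Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{PTV} F. Planchon, N. Tzvetkov, and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds.} Anal. PDE \textbf{10} (2017), 1123--1147.

\bibitem{So} V. Sohinger, \emph{Bounds on the growth of high Sobolev norms of solutions to nonlinear Schr\"odinger equations on $\R$.} Indiana Univ. Math. J. \textbf{60} (2011), 1487--1516.

\bibitem{St} G. Staffilani, \emph{On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations.} Duke Math. J. \textbf{86} (1997), 109--142.

\bibitem{Tao04} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation.} Dyn. Partial Differ. Equ. \textbf{1} (2004), 1--48.

\bibitem{Tao05} T. Tao, \emph{Global well-posedness and scattering for the higher-dimensional energy-critical nonlinear Schr\"odinger equation for radial data.} New York J. Math. \textbf{11} (2005), 57--80.

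\bibitem{Tao07} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations.} Dyn. Partial Differ. Equ. \textbf{4} (2007), 1--53.

\bibitem{TVZ} T. Tao, M. Visan, and X. Zhang, \emph{The nonlinear Schr\"odinger equation with combined power-type nonlinearities.} Comm. Partial Differential Equations \textbf{32} (2007), 1281--1343.

\bibitem{Wang} W.-M. Wang, \emph{Logarithmic bounds on Sobolev norms for time dependent linear Schr\"odinger equations.} Comm. Partial Differential Equations \textbf{33} (2008), 2164--2179.

\bibitem{Zhang} X. Zhang, \emph{On the Cauchy problem of 3-D energy-critical Schr\"odinger equations with subcritical perturbations.} J. Differential Equations \textbf{230} (2006), 422--445.

\end{thebibliography}

\end{document}
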